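\documentclass[11pt,reqno]{amsart}
\usepackage[margin=22mm]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[T1]{fontenc}
\allowdisplaybreaks
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Pp}{\mathbb P}
\newcommand{\Ee}{\mathbb E}
\newcommand{\Q}{\mathbb Q}
\newcommand{\I}{\mathbf 1}
\newcommand{\w}{\omega}
\newcommand{\e}{\varepsilon}
\newcommand{\sL}{\mathcal L}
\newcommand{\sC}{\mathcal C}
\newcommand{\sK}{\mathcal K}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[Non-reversible random walks with critical jump index]{Quenched homogenization for non-reversible random walks with critical jump index in dimension three and higher}
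\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider a random walk on $\Z^d$, $d\ge3$, in an i.i.d.\ environment whose jump rate from $x$ to $y$ is comparable to $|x-y|^{-d-2}$. The walk need not be reversible, balanced, isotropic or ballistic, and the disorder may be arbitrarily strong. We show that the environment seen from the walk has an invariant density with moments of all orders. We then prove that, in almost every environment, the centered walk converges to a Brownian motion on the space scale $k$ and the time scale $k^2/\log k$, at the optimal rate $(\log k)^{-1}$. The main case is $d=3$, where the underlying decision tree inequality is scale invariant and gives no decay. The missing gain comes from a zero--one law for recurrence and from the logarithmic divergence of the second moment of the jumps.

\medskip
\noindent\textbf{Keywords:} stochastic homogenization; random walk in random environment; long-range jumps; critical jump index; OSSS inequality

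\medskip
\noindent\textbf{MSC 2020:} 60K37; 60F17; 35B27; 60J27.
\end{abstract}
\maketitle

\section{Introduction and main result}\label{s1}

Stochastic homogenization asks whether a motion in a random medium looks, on large scales, like a motion in a constant one. The classical approach \cite{Ko,PV} needs an invariant measure for the environment seen from the particle which is absolutely continuous with respect to the law of the medium. Such a measure is explicit for reversible and for doubly stochastic walks, and for balanced walks it comes from a maximum principle \cite{La}. The quantitative theory \cite{AKM,GO} also relies on structure of this kind. A general i.i.d.\ environment has none. For such environments in $d\ge3$, invariance principles are known for small isotropic perturbations of the homogeneous motion \cite{BK,SZ}, under ballisticity conditions \cite{BZ,RS}, and when many coordinates perform an ordinary random walk \cite{BSZ}. An invariant density has been constructed for Dirichlet environments \cite{Sa}. For general nearest-neighbor walks with strong disorder the problem is open.

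The situation is similar for jump rates of order $|x-y|^{-d-\alpha}$. There are limit theorems for symmetric rates \cite{BCKW,CKW}, for divergence-free drifts \cite{CWY}, and for balanced rates with $\alpha\in(0,2]$ \cite{CCKW}. The last paper also allows unbalanced rates when $\alpha<1$, in which case the local drift disappears under scaling. For $\alpha>1$ the drift blows up under scaling, and its effect was analyzed by Fogedby \cite{Fo} through a formal expansion at weak disorder. The index $\alpha=2$ is critical: it separates stable from Gaussian behavior. For independent symmetric conductances with this index, Chen, Gu and Wang \cite{CGW} proved that the resolvents converge at the rate $(\log k)^{-\frac12+\frac1{2(d-2)}+\e}$ when $d>3$. Independently, Bou-Rabee and Dario \cite{BD} obtained the rate $(\log k)^{-1/2}$ for the heat equation in all dimensions. Both proofs depend on the Dirichlet form.

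Here we keep the critical index and give up the symmetry. Let $(X_t)_{t\ge0}$ be the Markov chain on $\Z^d$ generated by
\begin{equation}\label{e:L}
\sL^\w f(x):=\sum_{y\ne x}\bigl(f(y)-f(x)\bigr)J(x,y),\qquad J(x,y):=\frac{w_{x,y}}{|x-y|^{d+2}},
\end{equation}
and let $P^\w_x$ and $E^\w_x$ be its law and expectation when $X_0=x$. We call $\w_x:=(w_{x,x+z})_{z\ne0}$ the \emph{row} at $x$.

\medskip
\noindent\textbf{Assumption (H)}: {\it
\begin{itemize}
\item[(i)] The rows $\w_x$, $x\in\Z^d$, are independent and identically distributed.
\item[(ii)] There is $\kappa\in(0,1]$ such that $\kappa\le w_{x,y}\le\kappa^{-1}$ for all $x\neq y$.
\item[(iii)] For some $r_0<\infty$, the variables $w_{0,z}$ with $|z|>r_0$ are independent and have mean $1$.
\end{itemize}}
\medskip

Let $\Omega$ be the compact product space of all environments satisfying (ii), let $\Pp$ be the law of $\w$, and let $(\tau_x\w)_y:=\w_{x+y}$. A probability measure on $\Omega$ is \emph{invariant} if it is stationary for the process $(\tau_{X_t}\w)_{t\ge0}$. Put
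\[
V(\w):=\sum_{z\ne0}z\,J(0,z),\qquad t_k:=\frac{k^2}{\log k},\qquad a_0:=\frac{|\mathbb S^{d-1}|}{2d},
\]
and let $(W_t)_{t\ge0}$ be the Brownian motion generated by $a_0\Delta$, with $W_0=0$. The constant $a_0$ is the same as in \cite{CGW}.

\begin{theorem}\label{T:main}
Suppose that {\bf Assumption (H)} holds and that $d\ge3$.
\begin{itemize}
\item[(1)] There is an invariant probability measure $\Q$, equivalent to $\Pp$, such that $d\Q/d\Pp\in L^p(\Pp)$ for every $p<\infty$.
\item[(2)] Let $v:=\int V\,d\Q$ and $X^{(k)}_t:=k^{-1}(X_{t_kt}-v\,t_kt)$. For $\Pp$-almost every $\w$, the law of $X^{(k)}$ under $P^\w_0$ converges to the law of $W$ in the Skorokhod space $D([0,\infty);\R^d)$ as $k\to\infty$.
\item[(3)] There is an almost surely finite random variable $\sK$ such that, for all $k\ge2$, $t\ge0$ and $f\in C^3_b(\R^d)$,
\begin{equation}\label{e:rate}
\bigl|E^\w_0f(X^{(k)}_t)-Ef(W_t)\bigr|\le\frac{\sK(\w)(1+t)\|f\|_{C^3_b}}{\log k}.
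\end{equation}
\end{itemize}
\end{theorem}

We add some comments on the statement and its proof.

\begin{itemize}
\item[(i)] The short jumps are unrestricted apart from boundedness. For instance, take any bounded i.i.d.\ nearest-neighbor rates on $\Z^3$, and add jumps at the deterministic rate $\e|x-y|^{-5}$. After a linear time change the theorem applies, however small $\e>0$ is.

\item[(ii)] If the law of a row is invariant under $z\mapsto-z$, then $v=0$. Integrating \eqref{e:rate} against $e^{-\lambda t}dt$ then bounds the difference of the resolvents considered in \cite{CGW}, at every $x\in k^{-1}\Z^d$, by $\sK(\tau_{kx}\w)(\lambda^{-1}+\lambda^{-2})\|f\|_{C^3_b}/\log k$. The order $(\log k)^{-1}$ cannot be improved even for $w\equiv1$. To see this, take $f(x)=\cos(\vartheta\cdot x)$ with $\vartheta\neq0$ small, and use $\sum_z(1-\cos(\xi\cdot z))|z|^{-d-2}=a_0|\xi|^2\log(1/|\xi|)+O(|\xi|^2)$; see also \cite{BD}.

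\item[(iii)] We regard the walk as a randomized algorithm which reads the rows it visits. In time $T$ a single jump spreads it over a cube of side $\sqrt T$, after which it visits a given site with averaged probability $O(T^{1-d/2})$. The influences of all the rows on a quenched probability add up to $O(\sqrt T)$. The inequality of O'Donnell, Saks, Schramm and Servedio \cite{OSSS} therefore bounds the variance of this probability by $CT^{(3-d)/2}$. In dimension three this says nothing.

To get past this point, we construct an ergodic invariant measure, which may a priori be singular. If the walk is recurrent under it, then its range is sublinear. If it is transient, an $L^2$ form of the inequality shows that the variance tends to zero along most scales, and the critical jumps then force the walk to spread beyond $\sqrt T$. In both cases we gain a factor $o(1)$ in the hitting probabilities. This gain has no rate, but it is enough to exclude deep traps, and polynomial estimates follow.

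\item[(iv)] Symmetric conductances have dependent rows, so Theorem \ref{T:main} complements \cite{BD,CGW} and does not contain them. We do not treat $d\le2$ or walks without long jumps, and we give no tail bound for $\sK$.
\end{itemize}

Section \ref{s2} contains the influence estimates and the covariance inequalities. The gain described in (iii) is proved in Section \ref{s3}, and Section \ref{s4} turns it into bounds on the Green function. In Section \ref{s5} we construct the invariant density and estimate the correctors. Theorem \ref{T:main} is proved in Section \ref{s6}, which is the only place where (H)(iii) is used.

\section{Influence estimates and covariance inequalities}\label{s2}

From now on (H) holds and $d\ge3$. Constants $c,C>0$ depend only on $d$, $\kappa$, $\Pp$ and the parameters in their subscripts. We usually omit $\w$, and $\|\cdot\|_p$ is the norm of $L^p(\Pp)$. A function $\phi$ on $\Omega$ is identified with the stationary field $\phi(x):=\phi(\tau_x\w)$. For a probability measure $\nu$ on $\Z^d$ we write $u(\nu):=\sum_x\nu(x)u(x)$ and $\|\nu\|_\infty:=\max_x\nu(x)$. Let $B_r:=[-r,r]^d\cap\Z^d$ and
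\[
\Gamma(u)(x):=\sum_yJ(x,y)|u(y)-u(x)|^2=\sL|u|^2(x)-2\operatorname{Re}(\bar u\,\sL u)(x).
\]

For $T\ge1$ let $\zeta=\zeta_T$ be an independent exponential time of mean $T$, and set
\[
G_T:=(T^{-1}-\sL)^{-1},\qquad R_T:=T^{-1}G_T,\qquad g_T(y):=G_T(y,y),\qquad h_T(x,y):=\frac{G_T(x,y)}{g_T(y)}.
\]
Thus $R_T(x,\cdot)$ is the law of $X_\zeta$, and $h_T(x,y)$ is the probability of visiting $y$ before $\zeta$. We have $c\le g_T\le T$, and $g_T$ increases to a limit $g_\infty\le\infty$. By the Neumann series, $G_Tf(x)$ is continuous in $\w$ whenever $f$ is bounded and each $f(y)$ is continuous in $\w$. Let $\Pp_T$ be the averaged law of $\tau_{X_\zeta}\w$ when $X_0=0$, so that $\Ee_T[\phi]=\Ee[R_T\phi(0)]$. By stationarity,
\begin{equation}\label{e:range}
\sum_x\Ee\,h_T(x,y)=\sum_x\Ee\,h_T(0,x)=T\,\Ee_T[1/g_T]\le CT.
\end{equation}
Since $\sum_yJ(x,y)|y-x|\le C$, every stopping time $\sigma$ satisfies, in every environment,
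\begin{equation}\label{e:exit}
E^\w_x\sup_{t\le\sigma}|X_t-x|\le C\,E^\w_x\sigma.
\end{equation}

For $i\ge0$ let $A_i:=\{z\in\Z^d:2^i\le|z|_\infty<2^{i+1}\}$, and let $\Pi_if(x)$ be the average of $f$ over $x+A_i$. By (H)(ii) there is $c_0>0$ such that, with $\lambda_i:=c_04^{-i}$, the operator $\sL-\sum_i\lambda_i(\Pi_i-1)$ has nonnegative jump rates. We may therefore construct the walk with the help of independent Poisson \emph{clocks}, independent of $\w$. Clock $i$ has rate $\lambda_i$, and at each of its rings the walk makes an independent jump, uniform in $A_i$.

The \emph{influence} of the row $y$ on a continuous function $\Psi$ on $\Omega$, and the total influence, are
\[
D_y\Psi(\w):=\sup\{|\Psi(\w')-\Psi(\w)|:\w'_x=\w_x\text{ for }x\ne y\},\qquad I(\Psi):=\sup_\w\sum_yD_y\Psi(\w).
\]

\begin{proposition}\label{p:inf}{\bf(Influence estimates)} The following hold in every environment.
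\begin{itemize}
\item[(a)] Changing one row changes $G_T(x,x')$ by at most a factor $C$.
\item[(b)] If $u=G_Tf$, where $f$ is bounded and may depend on $\w$, then $G_T\Gamma(u)\le2G_T|uf|$ and
\[
D_yu(\nu)\le CG_T(\nu,y)\Gamma(u)(y)^{1/2}+C\sum_xG_T(\nu,x)D_yf(x).
\]
\item[(c)] If $h=h_T(\cdot,x_0)$, then $G_T\Gamma(h)\le2h$ and $D_yh(\nu)\le CG_T(\nu,y)\Gamma(h)(y)^{1/2}$.
\item[(d)] For every continuous $\phi$ on $\Omega$ with $|\phi|\le1$,
\[
I(R_T\phi(\nu))\le C(\sqrt T+I(\phi)),\qquad I(h_T(\nu,x_0))\le C\sqrt T,\qquad\sum_yD_yg_T(0)\le C\sqrt T\,g_T(0).
\]
Likewise $I(R_Tf(\nu))\le C\sqrt T$ for deterministic $f$ with $|f|\le1$.
\end{itemize}
\end{proposition}

\begin{proof}
Primes refer to an environment which differs from $\w$ only in the row $y$.

(a) Let $G^y_T$ be the Green function with additional killing on hitting $y$. Neither $G_T^y$ nor $h_T(\cdot,y)$ depends on the row $y$. The claim follows from (H)(ii), from $G_T(x,y)=h_T(x,y)g_T(y)$, and from the identities
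\begin{align*}
1/g_T(y)&=T^{-1}+\sum_zJ(y,z)(1-h_T(z,y)),\\
G_T(x,x')&=G^y_T(x,x')+G_T(x,y)\sum_zJ(y,z)G^y_T(z,x'),\qquad x'\ne y.
\end{align*}

(b) We have $\Gamma(u)\le-(T^{-1}-\sL)|u|^2+2|uf|$, and applying $G_T$ gives the first bound. Next, $u'-u=G'_T[(\sL'-\sL)u+f'-f]$. The function $(\sL'-\sL)u$ vanishes off $y$, and its modulus at $y$ is at most $C\Gamma(u)(y)^{1/2}$. Now use (a).

(c) The first bound is (b) with $f=\I_{\{x_0\}}/g_T(x_0)$. The function $h'-h$ vanishes at $x_0$ and solves $(T^{-1}-\sL')(h'-h)=(\sL'-\sL)h$ elsewhere. Hence $|h'-h|\le G'_T|(\sL'-\sL)h|$, and we conclude as before.

(d) By the Cauchy--Schwarz inequality, $\sum_yG_T(\nu,y)\Gamma(u)(y)^{1/2}\le(T\,G_T\Gamma(u)(\nu))^{1/2}$. Apply this, with (b) or (c), to $u=R_T\phi$, $h$, $G_T(\cdot,0)$ and $R_Tf$.
\end{proof}

An \emph{exploration} reads the rows at distinct sites $y_1,\dots,y_N$, one at a time, and returns an output $Y$ with $|Y|\le1$. Formally, let $U_0,U_1,\dots$ be independent uniform variables, independent of $\w$, and let $H_i:=(U_0,\w_{y_1},U_1,\dots,\w_{y_{i-1}},U_{i-1})$. The history $H_i$ determines either the next site $y_i$, or the decision $N=i-1$ together with $Y$. We write $\Pp,\Ee$ also for the joint law, and assume $\Ee N<\infty$. The \emph{revealment} of $y$ is
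\[
\delta(y):=\Pp(y\in\{y_1,\dots,y_N\}),\qquad\delta:=\sup_y\delta(y).
\]
Let $M(H_i,\w)$ be the mean output when the exploration is continued from $H_i$ in the environment $\w$. For $i\le N$ put $\iota_i:=[D_{y_i}M(H_i,\cdot)](\w)\le2$.

The basic example is the walk run until $\zeta_T$, which reads a row at its first visit to the site. If it starts from $\nu$, then $\delta(y)=\Ee\,h_T(\nu,y)$.

Below, $\Psi^y$ is the value of $\Psi$ after the row $y$ has been independently resampled. Part (a) is the two-function inequality of \cite{OSSS}, and all three parts are proved by the interpolation of that paper. Part (b) is in the spirit of the relation between revealment and noise sensitivity found by Schramm and Steif \cite{SS}.

\begin{proposition}\label{p:cov}{\bf(Covariance inequalities)} Let $F:=\Ee[Y\mid\w]$ for an exploration with real output, and let $\Psi:\Omega\to\R$ be continuous.
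\begin{itemize}
\item[(a)] $|\Cov(F,\Psi)|\le\sum_y\delta(y)\,\Ee|\Psi-\Psi^y|=2\sum_y\delta(y)\,\Ee(\Psi-\Psi^y)_+$.
\item[(b)] If $D_y\Psi\le\alpha_y+\beta_y$ with measurable $\alpha_y,\beta_y:\Omega\to[0,\infty)$, then
\[
|\Cov(F,\Psi)|\le\Bigl(\Ee\sum_{i\le N}\iota_i^2\Bigr)^{1/2}\Bigl(\delta\,\Ee\sum_y\alpha_y^2\Bigr)^{1/2}+\delta\,\Ee\sum_y\beta_y.
\]
\item[(c)] $|\Ee_T[\Psi(\nu)]-\Ee\Psi|\le CT\|\nu\|_\infty\sum_y\Ee(\Psi-\Psi^y)_+$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $\w'$ be a copy of $\w$, independent of everything else. Let $\w^i$ be obtained from $\w$ by replacing the rows $y_1,\dots,y_i$ with those of $\w'$. Given $H_i$, the unread rows of $\w$ and all the rows of $\w'$ are independent and have their original law. This has two consequences.
\begin{itemize}
\item[(A)] Given $H_i$, on $\{N\ge i\}$, the environment $\w^{i-1}$ has law $\Pp$, and $\w^i$ is obtained from it by resampling the row $y_i$.
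\item[(B)] The environment $\w^N$ has law $\Pp$ and is independent of $H_{N+1}$.
\end{itemize}
By (B),
\begin{equation}\label{e:hybrid}
\Cov(F,\Psi)=\Ee\bigl[Y(\Psi(\w)-\Psi(\w^N))\bigr]=\sum_{i\ge1}\Ee\bigl[\I_{\{N\ge i\}}Y(\Psi(\w^{i-1})-\Psi(\w^i))\bigr].
\end{equation}
Part (a) follows from (A), from $|Y|\le1$, and from the exchangeability of $\Psi$ and $\Psi^y$.

In the $i$-th term of \eqref{e:hybrid} we may replace $Y$ by $M(H_i,\w)$, by conditioning on $(H_i,\w,\w')$. Exchanging the rows $y_i$ of $\w$ and $\w'$ preserves their conditional law given $H_i$, and it exchanges $\w^{i-1}$ with $\w^i$. Averaging the term with its image under this exchange gives
\[
|\Cov(F,\Psi)|\le\frac12\,\Ee\sum_{i\le N}\iota_i\,D_{y_i}\Psi(\w^{i-1}).
\]
Use the Cauchy--Schwarz inequality for the contribution of $\alpha$, and $\iota_i\le2$ for that of $\beta$. By (A), $\Ee\sum_{i\le N}\alpha_{y_i}(\w^{i-1})^2=\sum_y\delta(y)\Ee\alpha_y^2$, and similarly for $\beta$. This proves (b).

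For (c), explore with the walk from $0$ until $\zeta_T$, and put $\Theta_x(\w):=\sum_z\nu(z)\Psi(\tau_{x+z}\w)$. Then $\Ee\Theta_{X_\zeta}(\w)=\Ee_T[\Psi(\nu)]$, while $\Ee\Theta_{X_\zeta}(\w^N)=\Ee\Psi$ by (B). For every $x$,
\[
|\Theta_x(\w^{i-1})-\Theta_x(\w^i)|\le\|\nu\|_\infty\sum_z|\Psi(\tau_z\w^{i-1})-\Psi(\tau_z\w^i)|.
\]
By (A) and stationarity, the right side has conditional mean $\|\nu\|_\infty\sum_y\Ee|\Psi-\Psi^y|$ given $H_i$. Sum over $i\le N$ and use $\Ee N\le CT$.
\end{proof}

Let $\sC_S$ be the class of continuous $\phi:\Omega\to[0,1]$ with the following two properties. First, $I(\phi)\le\sqrt S$. Second, there is an exploration with $Y\in[0,1]$ which, in every environment $\w$, has mean output $\phi(\w)$ and reads at most $S$ rows on average.

A continuous $[0,1]$-valued function of finitely many rows belongs to some $\sC_S$. If $\phi\in\sC_S$, then $\phi^2\in\sC_{4S}$ and $R_T\phi\in\sC_{C(S+T)}$: run two explorations in succession, and use Proposition \ref{p:inf}(d). Also,
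\begin{equation}\label{e:phiM}
\exp(-M/g_T(0))\in\sC_{CT}\qquad\text{for all }M>0.
\end{equation}
Indeed, the time spent at $0$ before $\zeta_T$ is exponential with mean $g_T(0)$, so this function is the probability that this time exceeds $M$. It is a $1$-Lipschitz function of $\log g_T(0)$, and $I(\log g_T(0))\le C\sqrt T$ by Proposition \ref{p:inf}(a),(d).

\begin{proposition}\label{p:conc}
If $\phi\in\sC_S$ and $T\le S$, then for all $a>0$,
\[
\Pp\bigl(|R_T\phi(\nu)-\Ee_T[\phi]|\ge a\bigr)\le2\exp\Bigl(-\frac{c\,a^2}{\|\nu\|_\infty S^{3/2}}\Bigr).
\]
\end{proposition}

\begin{proof}
Let $F:=R_T\phi(\nu)$. Run the exploration of $R_T\phi$ translated by an independent vector of law $\nu$. By stationarity, $\delta\le CS\|\nu\|_\infty$. Since $(e^{sF}-e^{sF^y})_+\le|s|e^{sF}D_yF$ and $I(F)\le C\sqrt S$, Proposition \ref{p:cov}(a) gives
\[
|\Cov(F,e^{sF})|\le C\|\nu\|_\infty S^{3/2}|s|\,\Ee e^{sF},\qquad s\in\R.
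\]
Divide by $\Ee e^{sF}$ and integrate in $s$. We get $\log\Ee e^{s(F-\Ee F)}\le C\|\nu\|_\infty S^{3/2}s^2$, and Markov's inequality finishes the proof.
\end{proof}

\section{A zero--one law and improved hitting estimates}\label{s3}

In this section $\operatorname{av}_j$ denotes the average over $n<j\le2n$. We say that $b_j\to0$ \emph{on average} if $\operatorname{av}_j|b_j|\to0$ as $n\to\infty$. Put
\[
\eta_j(M):=\Pp_{4^j}(g_{4^j}\ge M).
\]

The next proof compares two exponents. Within time $S$, a jump of length $r\sqrt S$ has probability of order $r^{-2}$. After such a jump, Proposition \ref{p:conc} gives deviation probabilities $e^{-cr^3}$. Among $n$ scales, the choice $r=n^{2/5}$ produces many such jumps, and it still allows a union bound over $e^{Cn}$ sites.

\begin{proposition}\label{p:01}{\bf(Zero--one law)} As $T\to\infty$, the measures $\Pp_T$ converge weakly to an invariant probability measure $\Q$. It satisfies $\Q(g_\infty=\infty)\in\{0,1\}$ and
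\begin{equation}\label{e:tight}
\limsup_{n\to\infty}\operatorname{av}_j\eta_j(M)\le\eta(M):=\Q[e^{1-M/g_\infty}],\qquad M>0.
\end{equation}
\end{proposition}

\begin{proof}
(1) Define the integer $\ell$ by $2^\ell\le n^{2/5}<2^{\ell+1}$, and put $Q_j:=\Pi_{j+\ell}R_{4^j}$. We claim that, in every environment,
\begin{equation}\label{e:mix}
\bigl\|R_Tf-\operatorname{av}_jR_TQ_jf\bigr\|_\infty\le Cn^{-1/10}\|f\|_\infty,\qquad T\ge4^{3n}.
\end{equation}
Let $b_j:=4^{-j}-T^{-1}$ and
\[
\mathcal N:=\sum_{n<j\le2n}\sum_se^{-b_j(\zeta-s)},
\]
where $s$ runs over the rings of clock $j+\ell$ before $\zeta=\zeta_T$. The compensation formula and the Markov property give
\begin{align*}
E^\w_x[\mathcal Nf(X_\zeta)]&=\sum_j\frac{\lambda_{j+\ell}}T\int_0^\infty\!\!\int_0^\infty e^{-(s+t)/T-b_jt}\,e^{s\sL}\Pi_{j+\ell}e^{t\sL}f(x)\,ds\,dt
=m\operatorname{av}_jR_TQ_jf(x),
\end{align*}
where $m:=c_0n4^{-\ell}\asymp n^{1/5}$. In particular, $\mathcal N$ has mean $m$. Given $\zeta$, both the mean and the variance of $\mathcal N$ are at most $\sum_j\lambda_{j+\ell}/b_j\le m(1+C4^{-n})$. Hence $\Var(\mathcal N/m)\le Cn^{-1/5}$, and \eqref{e:mix} follows.

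(2) Let $\phi_j\in\sC_{C4^j}$ for $n<j\le2n$. By Proposition \ref{p:conc},
\[
\Pp\bigl(|Q_j\phi_j(y)-\Ee_{4^j}[\phi_j]|\ge n^{-1/20}\bigr)\le2\exp(-c\,n^{-1/10}8^\ell)\le2\exp(-c\,n^{11/10}).
\]
Take a union bound over $j$ and $y\in B_{4^{21n}}$, and use \eqref{e:exit}. With probability at least $1-Ce^{-n}$ we obtain
\begin{equation}\label{e:unif}
|R_TQ_j\phi_j(x)-\Ee_{4^j}[\phi_j]|\le Cn^{-1/20}\qquad\text{for all }n<j\le2n,\ T\le4^{9n},\ x\in B_{4^{20n}}.
\end{equation}
Take $\phi_j=\phi\in\sC_{4^n}$. By \eqref{e:mix} and \eqref{e:unif}, $\Ee_T[\phi]$ varies by at most $Cn^{-1/20}$ over $T\in[4^{3n},4^{9n}]$. The successive intervals for $n,2n,4n,\dots$ overlap, and the errors are summable, so $\Ee_T[\phi]$ converges as $T\to\infty$. Continuous functions of finitely many rows are dense in $C(\Omega)$. Hence $\Pp_T$ has a weak limit $\Q$, and
\begin{equation}\label{e:Qrate}
|\Ee_T[\phi]-\Q[\phi]|\le Cn^{-1/20},\qquad\phi\in\sC_{4^n},\ T\ge4^{3n}.
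\end{equation}
The operator $\sL$ is bounded on $C(\Omega)$, and $\Ee_T[\sL\phi]=T^{-1}(\Ee_T[\phi]-\Ee\phi)\to0$. So $\Q$ is invariant.

(3) Let $\phi$ be a continuous $[0,1]$-valued function of finitely many rows, and let $T=4^{3n}$. By \eqref{e:mix}--\eqref{e:Qrate}, the maximum of $|R_T\phi-\Q[\phi]|$ over $B_{4^{20n}}$ tends to $0$ in probability. For large $n$ we have $(R_T\phi)^2\in\sC_{4^{4n}}$. Therefore \eqref{e:Qrate} and \eqref{e:exit} give
\[
\Q[(R_T\phi)^2]=\Ee_{4^{12n}}[(R_T\phi)^2]+o(1)=\Q[\phi]^2+o(1).
\]
Since $\Q[R_T\phi]=\Q[\phi]$, it follows that $R_T\phi\to\Q[\phi]$ in $L^1(\Q)$. This extends to all $\phi\in L^1(\Q)$, because $R_T$ is a contraction there. The walk is irreducible in every environment, so the event $A:=\{g_\infty=\infty\}$ is invariant under all shifts. Thus $R_T\I_A=\I_A$, which forces $\Q(A)\in\{0,1\}$.

(4) Finally take $\phi_j:=\exp(-M/g_{4^j})$, as allowed by \eqref{e:phiM}, and $T=4^{9n}$. We have $\phi_j\le\phi_{2n}\le e^{-M/g_\infty}$, and $\phi_{2n}\in\sC_{4^{3n}}$ for large $n$. Using \eqref{e:unif}, \eqref{e:mix} and \eqref{e:Qrate} in turn,
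\[
\operatorname{av}_j\Ee_{4^j}[\phi_j]\le\Ee[\operatorname{av}_jR_TQ_j\phi_{2n}(0)]+o(1)=\Ee_T[\phi_{2n}]+o(1)\le\Q[e^{-M/g_\infty}]+o(1).
\]
Since $\eta_j(M)\le e\,\Ee_{4^j}[\phi_j]$, this proves \eqref{e:tight}.
\end{proof}

Let $\nu_i$ be the uniform distribution on $[0,2^i)^d\cap\Z^d$, and put
\[
\theta_j:=2^j\sup_y\Ee\,h_{4^j}(\nu_j,y).
\]

\begin{proposition}\label{p:theta}{\bf(Improved hitting estimate)} We have $\theta_j\to0$ on average.
\end{proposition}

\begin{proof}
Write $T=4^j$. By \eqref{e:range}, $\theta_j\le2^{(3-d)j}\,\Ee_T[1/g_T]$, which settles $d\ge4$. For every $S$,
\[
\limsup_{T\to\infty}\Ee_T[1/g_T]\le\lim_{T\to\infty}\Ee_T[1/g_S]=\Q[1/g_S].
\]
Letting $S\to\infty$ settles the case $\Q(g_\infty=\infty)=1$. By Proposition \ref{p:01} we may therefore assume that $d=3$ and that $\eta(M)\to0$ as $M\to\infty$.

(1) Fix an integer $m\ge1$, and let $j>2m$. Let $\gamma_j$ be the supremum of $\Var(R_Tf(\nu_i))$ over $j-2m\le i\le j$ and over deterministic $f:\Z^3\to\mathbb C$ with $|f|\le1$. We show that $\gamma_j\to0$ on average.

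It suffices to consider real $f$. Put $u:=R_Tf$, $\nu:=\nu_i$ and $F:=u(\nu)$. Explore with the walk started from $\nu$, with output $f(X_\zeta)$. Then $\delta\le C_mT^{-1/2}$. By Proposition \ref{p:inf}(b), $G_T\Gamma(u)\le2$. The Cauchy--Schwarz inequality therefore gives
\begin{equation}\label{e:deep}
\Ee\sum_yG_T(\nu,y)\Gamma(u)(y)^{1/2}\I_{\{g_T(y)\ge M\}}\le(2T\eta_j(M))^{1/2}.
\end{equation}
At the first visit to $y$ the conditional mean of the output is $u(y)$. So the corresponding $\iota$ is at most $\min\{2,Cg_T(y)\Gamma(u)(y)^{1/2}\}$. This visit has quenched probability $G_T(\nu,y)/g_T(y)$. Splitting according to whether $g_T(y)<M_2$, and using $\iota^2\le2\iota$ in the opposite case, we get
\[
\Ee\sum_{l\le N}\iota_l^2\le CM_2+C(T\eta_j(M_2))^{1/2}.
\]
Next, $D_yF\le CG_T(\nu,y)\Gamma(u)(y)^{1/2}$. Write this bound as $\alpha_y+\beta_y$, where $\alpha_y$ is its restriction to $\{g_T(y)<M_1\}$. Since $G_T(\nu,y)\le g_T(y)$, we have $\sum_y\alpha_y^2\le CM_1$, while \eqref{e:deep} bounds $\Ee\sum_y\beta_y$. Proposition \ref{p:cov}(b) with $\Psi=F$ now gives
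\[
\gamma_j\le C_m\bigl(M_1M_2T^{-1/2}+M_1\eta_j(M_2)^{1/2}\bigr)^{1/2}+C_m\eta_j(M_1)^{1/2}.
\]
By \eqref{e:tight} and Jensen's inequality,
\[
\limsup_{n\to\infty}\operatorname{av}_j\gamma_j\le C_m\bigl(M_1^{1/2}\eta(M_2)^{1/4}+\eta(M_1)^{1/2}\bigr).
\]
Let $M_2\to\infty$ and then $M_1\to\infty$.

(2) Let $e_\xi(x):=\exp(\sqrt{-1}\,\xi\cdot x)$, and let $p_j(\xi):=\Ee[R_Te_\xi(0)]$ be the averaged characteristic function of $X_\zeta$. We show that $p_j(2^{-j}\vartheta)\to0$ on average, for every $\vartheta\in\R^3\setminus\{0\}$.

Take $m$ with $2^m\ge|\vartheta|$. Put $\xi:=2^{-j}\vartheta$, $u:=R_Te_\xi$ and $p:=p_j(\xi)$. For $j-2m\le i<j-m$ let
\[
\hat\nu_i:=e_\xi(\nu_i),\qquad\Psi_i:=|u(\nu_i)-p\hat\nu_i|^2,
\]
and let $\nu_i'$ be the translate of $\nu_i$ by $(2^{i+2},0,0)$. Then $\Ee\Psi_i\le\gamma_j$. By Proposition \ref{p:inf}(d), $\sum_y\Ee(\Psi_i-\Psi_i^y)_+\le C\sqrt T\,\Ee\sqrt{\Psi_i}$. So Proposition \ref{p:cov}(c) yields
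\begin{equation}\label{e:transfer}
\Ee_T[\Psi_i(\nu'_i)]\le C_m\sqrt{\gamma_j}.
\end{equation}

Since $i\ge1$ and $2^i|\xi|\le1$, the variance of $z\mapsto p\hat\nu_ie_\xi(z)$ under $\nu'_i$ is
\[
|p|^2|\hat\nu_i|^2(1-|\hat\nu_i|^2)\ge c\,4^i|\xi|^2|p|^2.
\]
Note that $\Psi_i(z)=|\sum_x\nu_i(x)u(z+x)-p\hat\nu_ie_\xi(z)|^2$, and that $\nu'_i*\nu_i\le C\Pi_{i+2}(0,\cdot)$. Hence
\[
c\,4^i|\xi|^2|p|^2\le\sum_z\nu'_i(z)|p\hat\nu_ie_\xi(z)-u(0)|^2\le2\Psi_i(\nu'_i)+C4^i\sum_{z\in A_{i+2}}J(0,z)|u(z)-u(0)|^2.
\]
Divide by $4^i$ and sum over the $m$ values of $i$. The shells are disjoint, so
\[
m|\xi|^2|p|^2\le C\,\Gamma(u)(0)+C_mT^{-1}\sum_i\Psi_i(\nu'_i).
\]
This is where the critical index helps: every shell contributes the same amount to the left side. The field $\Gamma(u)$ is stationary, so $\Ee_T[\Gamma(u)]=T^{-1}\Ee[G_T\Gamma(u)(0)]\le2/T$. Applying $\Ee_T$ and \eqref{e:transfer}, we arrive at
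\[
m|\vartheta|^2|p_j(2^{-j}\vartheta)|^2\le C+C_m\sqrt{\gamma_j}.
\]
Average over $j$, let $n\to\infty$ using (1), and then let $m\to\infty$.

(3) We have $h_T\le CTR_T$. Also $\nu_j\le C\,\nu_{j+1}*\check\nu_{j+1}$, where $\check\nu(x):=\nu(-x)$. The Fourier transform of this convolution at $2^{-j}\vartheta\in[-\pi,\pi]^3$ is at most $C\prod_l(1+|\vartheta_l|)^{-2}$. By stationarity and Fourier inversion,
\[
\theta_j\le C\int_{\R^3}|p_j(2^{-j}\vartheta)|\prod_{l=1}^3(1+|\vartheta_l|)^{-2}\,d\vartheta.
\]
The proposition follows from (2) by dominated convergence.
\end{proof}

\section{Green function estimates}\label{s4}

\begin{proposition}\label{p:g}{\bf(Absence of deep traps)} For all $p<\infty$ and $\e>0$, we have $\|g_T(0)\|_p\le C_{p,\e}T^\e$.
\end{proposition}

\begin{proof}
Fix integers $p,m\ge1$. For $j>m$ write $T=4^j$, $i=j-m$, $g=g_T(0)$ and $h=h_T(\cdot,0)$. Let $\sigma$ be the first ring of clock $i$. Dynkin's formula for $u:=G_{4^i}(\cdot,0)$, which satisfies $0\le u\le g_{4^i}(0)$, gives
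\[
E^\w_0\int_0^\sigma\I_{\{X_t=0\}}\,dt\le u(0)+4^{-i}E^\w_0\int_0^\sigma u(X_t)\,dt\le C_0\,g_{4^i}(0),\qquad C_0:=1+c_0^{-1}.
\]
By the Markov property at $\sigma$,
\begin{equation}\label{e:renew}
g\le C_0\,g_{4^i}(0)+\bar h\,g,\qquad\bar h:=\sup_x\Pi_ih(x).
\end{equation}

Partition $\Z^d$ into cubes $\Lambda$ of side $2^i$, and let $F_\Lambda$ be the average of $h$ over $\Lambda$. Then $\bar h^3\le C\sum_\Lambda F_\Lambda^3$. The walk started uniformly in $\Lambda$, with output the indicator of a visit to $0$, is an exploration with mean output $F_\Lambda$. Its revealment $\delta_\Lambda$ satisfies $\Ee F_\Lambda=\delta_\Lambda(0)$. By the definition of $\theta_j$ and by \eqref{e:range},
\[
\delta_\Lambda(y)\le C_m\theta_jT^{-1/2},\qquad\sum_\Lambda\delta_\Lambda(y)\le C_mT^{-1/2}.
\]
We apply Proposition \ref{p:cov}(a) twice, bounding the influences by Proposition \ref{p:inf}(d). With $\Psi=g^p$ we obtain
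\[
\sum_\Lambda\Ee[F_\Lambda g^p]\le C_mT^{-1/2}\Bigl(\Ee g^p+\Ee\sum_ypg^{p-1}D_yg\Bigr)\le C_{m,p}\,\Ee g^p.
\]
With $\Psi=F_\Lambda^2g^p$ we have $(\Psi-\Psi^y)_+\le2F_\Lambda g^pD_yF_\Lambda+pF_\Lambda^2g^{p-1}D_yg$, and so
\[
\Ee[F_\Lambda^3g^p]\le C_{m,p}\,\theta_j\,\Ee[F_\Lambda g^p].
\]
These two bounds and H\"older's inequality give $\Ee[\bar hg^p]\le C_{m,p}\theta_j^{1/3}\,\Ee g^p$.

Call $j$ good if $C_{m,p}\theta_j^{1/3}\le1/2$. For good $j$, multiply \eqref{e:renew} by $g^{p-1}$ and take expectations. This gives
\[
\|g_{4^j}(0)\|_p\le2C_0\|g_{4^{j-m}}(0)\|_p.
\]
For every $j$, the resolvent identity gives $g_{4^j}\le4g_{4^{j-1}}$. By Proposition \ref{p:theta}, the indices which are not good have density zero. Descend from $j$ in steps of $m$ at good indices and in steps of $1$ otherwise. We find
\[
\limsup_{j\to\infty}j^{-1}\log\|g_{4^j}(0)\|_p\le m^{-1}\log(2C_0).
\]
Since $C_0$ does not depend on $m$ and $g_T$ increases with $T$, the proposition follows.
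\end{proof}

From now on, all time scales are powers of $4$. An event holds \emph{with overwhelming probability} if its complement has probability at most $C_KT^{-K}$ for every $K$, uniformly in any site on which it depends. Define
\[
\mu_T(y):=\sum_{x\in B_{T^{10}}}R_T(x,y),\qquad B^*:=B_{T^{100d}}.
\]
By \eqref{e:exit}, every $\nu$ supported in $B_{T^{10}}$ satisfies
\begin{equation}\label{e:far}
\sum_{y\notin B^*}G_T(\nu,y)\le CT^{2-100d}.
\end{equation}

\begin{proposition}\label{p:mu}
For every $\e>0$, we have $\sup_y\mu_T(y)\le T^\e$ with overwhelming probability.
\end{proposition}

\begin{proof}
Let $\e\in(0,1)$, and let $\nu$ be uniform on $B_{T^{10}}$. Consider the statement
\begin{equation}\label{e:ind}
\text{for each }y,\quad h_T(\nu,y)\le T^{-l\e}\quad\text{with overwhelming probability.}
\end{equation}
It is trivial for $l=0$. We show that it passes from $l$ to $l+1$ whenever $l\e\le10d-1-10\e$. This is enough. Indeed, $\mu_T(y)\le CT^{10d-1}h_T(\nu,y)g_T(y)$, so Proposition \ref{p:g} and a union bound then give $\mu_T\le CT^{11\e}$ on $B^*$. Outside $B^*$ we use \eqref{e:far}, and $\e$ is arbitrary.

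Fix $x_0$, and put
\[
h:=h_T(\cdot,x_0),\qquad n:=\lceil T^{(l+1)\e}\rceil,\qquad F:=1-(1-h(\nu))^n.
\]
For an integer $q\ge2$, run $q$ groups of $n$ walks, one walk after another. Given $\w$ the walks are independent, and each starts from $\nu$ and has an exponential lifetime of mean $T$. Let $Y_r$ be the indicator that some walk of the group $r$ visits $x_0$. The output $Y:=Y_1\cdots Y_q$ has quenched mean $F^q$. By \eqref{e:range},
\begin{equation}\label{e:delta}
\Ee F+\delta\le C_q\,n\,T^{1-10d}\le C_qT^{-9\e}.
\end{equation}
Set $m(y):=nG_T(\nu,y)$ and
\[
\Sigma:=\sum_ym(y)\bigl(g_T(y)+m(y)\bigr)\Gamma(h)(y).
\]
We always have $\Sigma\le CT^C$, and $\sum_ym(y)\Gamma(h)(y)\le2nh(\nu)$ by Proposition \ref{p:inf}(c). By \eqref{e:ind} and Proposition \ref{p:g}, with overwhelming probability $nh(\nu)\le2T^\e$ and $g_T+m\le CT^{2\e}$ on $B^*$. Together with \eqref{e:far}, this gives $\Sigma\le CT^{3\e}$ with overwhelming probability.

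By Proposition \ref{p:inf}(c), $D_yF\le Cm(y)\Gamma(h)(y)^{1/2}$. Changing one row changes $F$ by at most a factor $C$, by Proposition \ref{p:inf}(a) and the concavity of $s\mapsto1-(1-s)^n$. Hence
\[
\sum_y(D_yF^q)^2\le C_qF^{q-2}\Sigma.
\]
Suppose that the row $y$ is about to be read by a walk of the group $r$, and that $n'$ walks of this group have not yet started. The conditional mean of the output is then $Y_1\cdots Y_{r-1}\,\Xi\,F^{q-r}$. Here $\Xi=1$ if the group has already visited $x_0$, and $\Xi=1-(1-h(y))(1-h(\nu))^{n'}$ otherwise. The corresponding $\iota$ is therefore at most
\[
C_q\,Y_1\cdots Y_{r-1}\,F^{(q-r-1)_+}\bigl(g_T(y)+m(y)\bigr)\Gamma(h)(y)^{1/2}.
\]
Given $\w$, the group $r$ is independent of the earlier groups, and it visits $y$ with probability at most
\[
\min\Bigl\{1,\frac{m(y)}{g_T(y)}\Bigr\}\le\frac{2m(y)}{g_T(y)+m(y)}.
\]
Since $r-1+2(q-r-1)_+\ge q-2$, we get $\Ee\sum_i\iota_i^2\le C_q\Ee[F^{q-2}\Sigma]$.

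Proposition \ref{p:cov}(b) with $\beta=0$ now gives $\Var(F^q)\le C_q\sqrt\delta\,\Ee[F^{q-2}\Sigma]$. Also $(\Ee F^q)^2\le\Ee F\,\Ee F^{q-2}$. By \eqref{e:delta}, for every $K$,
\[
\Ee F^{2q}\le C_qT^{-\e}\,\Ee F^{q-2}+O(T^{-K}).
\]
Apply this along $q_1=2$, $q_{s+1}=2q_s+2$. We obtain $\Ee F^{2q_s}=O(T^{-s\e})$ for every $s$, uniformly in $x_0$. Since $F\ge1/2$ when $h(\nu)\ge1/n$, this proves \eqref{e:ind} for $l+1$.
\end{proof}

\section{The invariant density and corrector estimates}\label{s5}

We use the moment form of the Efron--Stein inequality \cite[Theorem 2]{BBLM}: for continuous $\Psi$ and $p\ge2$,
\begin{equation}\label{e:ES}
\|\Psi-\Ee\Psi\|_p\le C_p\Bigl\|\Bigl(\sum_y(D_y\Psi)^2\Bigr)^{1/2}\Bigr\|_p.
\end{equation}
It extends from finitely many rows to all rows by martingale convergence. Throughout this section,
\[
T=4^j,\qquad i:=\lceil4j/5\rceil,\qquad S:=4^i\asymp T^{4/5},\qquad\pi:=\Pi_i(0,\cdot)=\Pi_i(\cdot,0).
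\]
In particular, $\|\pi\|_\infty\le T^{-6/5}$.

\begin{proposition}\label{p:dens}
The measure $\Q$ of Proposition \ref{p:01} is equivalent to $\Pp$, and $d\Q/d\Pp\in L^p(\Pp)$ for every $p<\infty$.
\end{proposition}

\begin{proof}
The density of $\Pp_T$ with respect to $\Pp$ is $\sum_xR_T(x,0)$. By \eqref{e:exit} and stationarity, it is within $CT^{-9}$ of $\mu_T(0)$ in $L^1(\Pp)$.

Let $T'\in\{T,4T\}$, $u:=R_{T'}\pi$, and let $\rho$ be the sum of $u$ over $B_{(T')^{10}}$. As above, $\Ee\sum_xu(x)=1$ and $\|\sum_xu(x)-\rho\|_1\le CT^{-9}$. By Proposition \ref{p:inf}(b),
\[
D_y\rho\le CT'\mu_{T'}(y)\Gamma(u)(y)^{1/2},\qquad\sum_yT'\mu_{T'}(y)\Gamma(u)(y)\le2\|\pi\|_\infty\,\rho.
\]
Hence \eqref{e:ES} and Proposition \ref{p:mu} give $\Var\rho\le C_\e T^{-1/5+\e}$. So $\|\sum_xu(x)-1\|_1\le CT^{-1/11}$. By stationarity, every measurable $\psi$ on $\Omega$ with $|\psi|\le1$ satisfies
\begin{equation}\label{e:flat}
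\bigl|\Ee[R_{T'}\Pi_i\psi(0)]-\Ee\psi\bigr|=\Bigl|\Ee\Bigl[\psi\Bigl(\sum_xu(x)-1\Bigr)\Bigr]\Bigr|\le CT^{-1/11}.
\end{equation}

Let $\sL^\circ:=\sL-\lambda_i(\Pi_i-1)$ and $R^\circ:=\lambda_i(\lambda_i-\sL^\circ)^{-1}$. This Markov kernel does not depend on $T'$, and $\Pi_iR^\circ-1=\lambda_i^{-1}\sL R^\circ$. Since $R_{T'}\sL=(R_{T'}-1)/T'$, we get
\[
|R_{T'}\Pi_iR^\circ\phi-R_{T'}\phi|\le CS/T\qquad\text{if }|\phi|\le1.
\]
By \eqref{e:flat} with $\psi=R^\circ\phi$, both $\Ee_T[\phi]$ and $\Ee_{4T}[\phi]$ are within $CT^{-1/11}$ of $\Ee[R^\circ\phi]$. Therefore
\[
\|\mu_{4T}(0)-\mu_T(0)\|_1\le CT^{-1/11}.
\]
Proposition \ref{p:mu} gives $\|\mu_T(0)\|_{2p}\le C_{p,\e}T^\e$. By interpolation, $\mu_T(0)$ converges in every $L^p(\Pp)$. Its limit $\mu$ is the density of $\Q$.

Invariance gives $\mu(0)=\sum_x\mu(x)R_1(x,0)$ almost surely, and $R_1>0$. So, up to a null set, $\mu(0)=0$ implies that $\mu(x)=0$ for all $x$. The latter event is shift invariant and $\Ee\mu=1$, so it has probability zero.
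\end{proof}

With $v=\Q[V]$, define the approximate corrector
\[
\chi_T:=G_T(V-v),\qquad\text{so that}\qquad\sL\chi_T=T^{-1}\chi_T-V+v.
\]
It is a stationary field, $|\chi_T|\le CT$, and $\Q[\chi_T]=0$. The differences $\psi_T:=\chi_{4T}-\chi_T$ satisfy
\begin{equation}\label{e:psi}
|\psi_T|+T|\sL\psi_T|\le2(|\chi_T|+|\chi_{4T}|).
\end{equation}

\begin{proposition}\label{p:chi}
For every $p<\infty$, we have $\|\chi_T\|_p\le C_pT^{5/12}$.
\end{proposition}

\begin{proof}
Let $\e:=1/240$. For a stationary field $Z$ put $Z^*:=\max_{B^*}|Z|$. We may take $p$ so large that $\|Z^*\|_p\le CT^\e\|Z\|_p$. Let
\[
s(T):=1+\max_{T'\le T}\|\chi_{T'}\|_p/\sqrt{T'}.
\]

For $T'<T$, apply Proposition \ref{p:inf}(b) to $\psi_{T'}=G_T(T^{-1}-\sL)\psi_{T'}$. By \eqref{e:psi} and \eqref{e:far},
\[
G_T\Gamma(\psi_{T'})(\pi)\le C\,\frac T{T'}\,(\chi_{T'}^*+\chi_{4T'}^*+1)^2.
\]
Since $\chi_T=\chi_1+\sum_{T'<T}\psi_{T'}$, the energy $\mathcal E:=G_T\Gamma(\chi_T)(\pi)$ satisfies $\|\mathcal E^{1/2}\|_p\le CT^{1/2+2\e}s(T)$.

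The vector $V(x)$ depends only on the row $x$. So Proposition \ref{p:inf}(b) also gives
\[
\sum_y(D_y\chi_T(\pi))^2\le C(\mathcal E+T)\sup_yG_T(\pi,y).
\]
By Proposition \ref{p:mu}, the supremum is at most $T^{-1/5+\e}$ with overwhelming probability. Hence \eqref{e:ES} yields
\begin{equation}\label{e:smooth}
\|\Pi_i\chi_T-\Ee\chi_T\|_p\le C_pT^{2/5+3\e}s(T).
\end{equation}

It remains to remove the averaging. Let $\sigma$ be the first ring of clock $i$. The resolvent identity reads $\chi_T-\chi_S=(S^{-1}-T^{-1})G_T\chi_S$. By the Markov property at $\sigma$,
\[
\chi_T(0)=\chi_S(0)+\Bigl(\frac1S-\frac1T\Bigr)E^\w_0\int_0^\sigma e^{-t/T}\chi_S(X_t)\,dt+E^\w_0\bigl[e^{-\sigma/T}\bigl(\Pi_i\chi_T(X_{\sigma-})-\chi_S(X_\sigma)\bigr)\bigr].
\]
The vector $a:=E[e^{-\sigma/T}]\,\Ee\chi_T$ is deterministic. By \eqref{e:exit} and the Cauchy--Schwarz inequality, paths which leave $B^*$ by time $\sigma$ contribute $O(1)$. Thus
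\[
|\chi_T(0)-a|\le C\chi_S^*+(\Pi_i\chi_T-\Ee\chi_T)^*+C.
\]
Moreover, $|a|=|\Q[\chi_T-a]|\le C\|\chi_T-a\|_p$ by Proposition \ref{p:dens}. With \eqref{e:smooth}, we conclude that
\[
\|\chi_T\|_p\le C_pT^{2/5+4\e}s(T)=C_pT^{5/12}s(T).
\]
Since $5/12<1/2$, this forces $s(T)$ to be bounded, and the proposition follows.
\end{proof}

\section{Proof of Theorem \ref{T:main}}\label{s6}

\begin{proof}[Proof of Theorem $\ref{T:main}$]
Part (1) is Proposition \ref{p:dens}. The other two parts take three steps. The dyadic summation of approximate correctors in Step 1 follows Maxwell and Woodroofe \cite{MW}.

\smallskip
{\bf Step 1:} We collect all the error terms in one stationary field. Define
\begin{align*}
K:=1&+\sup_{r\ge1}\Bigl|\sum_{0<|z|\le r}\frac{z\otimes z}{|z|^{d+2}}(w_{0,z}-1)\Bigr|\\
&+\sup_T\Bigl(\Gamma(\chi_T)(0)+\sum_zJ(0,z)|z||\chi_T(z)-\chi_T(0)|+|T^{-9/20}\chi_T(0)|^{40}\Bigr).
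\end{align*}
We claim that $K\in L^1(\Q)$. The first supremum is in $L^2(\Pp)\subset L^1(\Q)$, by (H)(iii) and Doob's inequality. By invariance, \eqref{e:psi}, and Propositions \ref{p:dens} and \ref{p:chi},
\[
\Q[\Gamma(\psi_T)]=-2\Q[\psi_T\cdot\sL\psi_T]\le CT^{-1/6}.
\]
Splitting the sum at $|z|=T^2$, we also have
\[
\sum_zJ(0,z)|z||\psi_T(z)-\psi_T(0)|\le C\bigl(\log(2T)\,\Gamma(\psi_T)(0)\bigr)^{1/2}+CT^{-1}.
\]
Summing over $T=4^j$, with the triangle inequality for $\Gamma^{1/2}$, controls the first two terms in the second supremum. The $\Q$-means of the last term are summable in $j$, because $5/12<9/20$. This proves the claim.

The maximal ergodic theorem for Markov semigroups with an invariant probability measure \cite[Section VIII.7]{DS} now shows that
\[
\sK_0(\w):=\sup_{t>0}\frac1t\int_0^tE^\w_0K(X_s)\,ds
\]
is finite $\Q$-almost surely, and hence $\Pp$-almost surely. Fix $\w$ with $\sK_0(\w)<\infty$. Given $k\ge2$, choose $T\in[k^2,4k^2)$.

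After each jump the walk stays put for a unit of time with probability at least $c$. So $E^\w_0\sup_{s\le t}K(X_s)\le C(1+t)\sK_0$. Since $|\chi_T|\le Ck^{9/10}K^{1/40}$, Jensen's inequality gives
\begin{equation}\label{e:supchi}
E^\w_0\sup_{s\le t_kt}|\chi_T(X_s)|\le Ck^{19/20}(1+t)\sK_0.
\end{equation}
Finally, by the symmetries of the lattice and comparison with an integral,
\begin{equation}\label{e:second}
\sum_{0<|z|\le r}J(x,x+z)\,z\otimes z=2a_0(\log r)\operatorname{Id}+O(K(x)),\qquad r\ge1.
\end{equation}

\smallskip
{\bf Step 2:} We prove part (2). Let $Z_t:=X_t-\int_0^tV(X_s)\,ds$, and let $M_t$ be the martingale part of $\chi_T(X_t)$. Then
\[
X_t-vt=Z_t+M_t+\chi_T(0)-\chi_T(X_t)+T^{-1}\int_0^t\chi_T(X_s)\,ds.
\]
By \eqref{e:supchi}, the last three terms are $o(k)$ in probability, uniformly on $[0,t_kt]$. So is $M$, since
\[
E^\w_0\sup_{s\le t_kt}|M_s|^2\le4E^\w_0\int_0^{t_kt}\Gamma(\chi_T)(X_s)\,ds\le4t_kt\,\sK_0=o(k^2).
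\]

The martingale $Z$ is the compensated sum of the jumps of $X$. Let $r_k:=k(\log k)^{-1/4}$. A jump longer than $r_k$ occurs before time $t_kt$ with probability at most $Ct_kt\,r_k^{-2}\to0$. The compensator of these jumps is at most $Ct_kt\,r_k^{-1}=o(k)$. After rescaling, the compensated sum of the remaining jumps is a martingale with jumps of size at most $r_k/k\to0$. By \eqref{e:second}, its predictable quadratic variation at time $t$ is
\[
2a_0t\,\frac{\log r_k}{\log k}\operatorname{Id}+O\Bigl(k^{-2}\int_0^{t_kt}K(X_s)\,ds\Bigr),
\]
which converges to $2a_0t\operatorname{Id}$ in $L^1(P^\w_0)$. The functional central limit theorem for martingales \cite[Theorem 7.1.4]{EK} gives the convergence to $W$.

\smallskip
{\bf Step 3:} We prove part (3). Assume $\|f\|_{C^3_b}\le1$ and fix $t$. For $s\in[0,t]$ let $\bar u(s,y):=Ef(y+W_{t-s})$. Then $\partial_s\bar u+a_0\Delta\bar u=0$, and the spatial derivatives of $\bar u$ up to order three are bounded by $C$. Define
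\[
U(s,x):=\bar u(s/t_k,y),\qquad y:=k^{-1}(x+\chi_T(x)-vs).
\]
Fix $(s,x)$, omit the time argument of $\bar u$, and let $\varrho(a):=\bar u(y+a)-\bar u(y)-\nabla\bar u(y)\cdot a$. Since $V+\sL\chi_T-v=T^{-1}\chi_T$,
\[
(\partial_s+\sL)U(s,x)=-\frac{a_0}{t_k}\Delta\bar u(y)+\frac{\nabla\bar u(y)\cdot\chi_T(x)}{kT}+\sum_zJ(x,x+z)\,\varrho\Bigl(\frac{z+\chi_T(x+z)-\chi_T(x)}k\Bigr).
\]
The second term is $O(k^{-2}K(x))$. We have $|\varrho(a+a')-\varrho(a)|\le C(|a||a'|+|a'|^2)$. So we may replace the argument of $\varrho$ by $z/k$, at a total cost $O(k^{-2}K(x))$. Next,
\[
\Bigl|\varrho(z/k)-\frac{z\cdot\nabla^2\bar u(y)z}{2k^2}\I_{\{|z|\le k\}}\Bigr|\le C\min\{|z/k|^3,|z/k|\},
\]
and the sum of the right side against $J(x,x+z)$ is $O(k^{-2})$. By \eqref{e:second}, the quadratic terms add up to $a_0t_k^{-1}\Delta\bar u(y)+O(k^{-2}K(x))$. Altogether,
\[
|(\partial_s+\sL)U(s,x)|\le Ck^{-2}K(x).
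\]
Dynkin's formula then gives
\[
|E^\w_0U(t_kt,X_{t_kt})-U(0,0)|\le Ck^{-2}t_kt\,\sK_0=\frac{Ct\,\sK_0}{\log k}.
\]
By \eqref{e:supchi}, the two terms on the left are within $Ck^{-1/20}(1+t)\sK_0$ of $E^\w_0f(X^{(k)}_t)$ and $Ef(W_t)$, respectively. This proves \eqref{e:rate} with $\sK:=C\sK_0$.
\end{proof}

\end{document}
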